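# The L'vov–Kaplansky conjecture in the linear range, and for 2×2 matrices over every field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the L'vov–Kaplansky conjecture for multilinear polynomials of degree $m$ on $n\times n$ matrices over any infinite field when $n\ge Cm$, where $C$ depends only on the characteristic. This also proves Mesyan's conjecture over infinite fields up to a constant factor in $n$. The previous threshold exceeded $2^{(m!)^{m!}}$ and applied over $\mathbb C$. In characteristic zero our result holds for all finite-dimensional simple algebras $M_n(D)$, with $C$ independent of the division algebra $D$. We also prove the L'vov–Kaplansky conjecture for $2\times2$ matrices over every field, in every degree.

## 1. Introduction

A multilinear polynomial of degree $m$ over a field $K$ is a linear combination of the words $x_{\pi(1)}\cdots x_{\pi(m)}$, $\pi\in S_m$. Write $f(A)$ for the set of values of $f$ on an algebra $A$. There are two main conjectures about these sets.

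* **L'vov–Kaplansky** [Dn, Problem 1.98]. The set $f(M_n(K))$ is a vector space.
* **Mesyan** [Me]. If $f\neq0$ and $n\ge m-1$, then $f(M_n(K))\supseteq\mathfrak{sl}_n(K)$.

### Previous results

*Size two.* The first conjecture holds for $n=2$ over quadratically closed fields (Kanel-Belov, Malev and Rowen [KMR]) and over $\mathbb R$ (Malev [Ma]). Over an arbitrary field, Malev showed that the image is $0$, is $K$, or contains $\mathfrak{sl}_2(K)$, and left the conjecture open.

*Small degree.* The first conjecture holds for $m\le3$ over algebraically closed fields of characteristic zero [DK, V1]. The second is known for $m\le4$, with restrictions on the field [Me, BW, FMS].

*Large matrices.* Vitas [V2] recently proved the first conjecture over $\mathbb C$ for $n\ge N_m$. His threshold $N_m$ exceeds $2^{(m!)^{m!}}$.

*Simple algebras.* Let $D$ be a division algebra and $n\ge2$. If $D$ is finite-dimensional, every noncentral element of $M_n(D)$ of reduced trace zero is a commutator (Amitsur and Rowen [AR]). If $D$ has infinite center, $[x_1,x_2][x_3,x_4]$ is surjective on $M_n(D)$ (Brešar, Gardella and Thiel [BGT]). Brešar, Jang and Robert [BJR] proved that this polynomial is surjective on every noncommutative finite-dimensional simple algebra, and related this to the general question of when images are vector spaces. Neither of the first two statements extends to $n=1$ [Ja, KV].

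### New results

**Theorem A.** *There is an absolute constant $C$ with the following property. Let $K$ be an infinite field, $D$ a division algebra over $K$, and $f\ne0$ a multilinear polynomial of degree $m$ over $K$. Let $A=M_n(D)$ with $n\ge Cm$.*

1. *If $f$ is not a sum of commutators in the free algebra, then $f(A)=A$.*
2. *If $f$ is a sum of commutators and $D$ is finite-dimensional over its center, then $f(A)$ contains every noncentral element of reduced trace zero. If moreover $p=\operatorname{char}K$ divides $n$ and $n\ge Cpm$, then $f(A)$ also contains the center.*

A sum of commutators only takes values of reduced trace zero, so we obtain the following.

**Corollary.** *Let $f$ and $K$ be as above.*

* *The image $f(M_n(K))$ is $\mathfrak{sl}_n(K)$ or $M_n(K)$ if $n\ge Cm$ and $\operatorname{char}K\nmid n$. In characteristic $p>0$ this holds for all $n\ge Cpm$.*
* *In characteristic zero, $f(A)$ is $[A,A]$ or $A$ for every finite-dimensional simple algebra $A=M_n(D)$ with $n\ge Cm$.*

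Linear growth is optimal in Theorem A, because the standard polynomial of degree $2n$ vanishes on $M_n(K)$ by the Amitsur–Levitzki theorem.

**Theorem B.** *For every field $K$ and every multilinear polynomial $f$, the image $f(M_2(K))$ is $0$, $K$, $\mathfrak{sl}_2(K)$ or $M_2(K)$.*

We do not prove the full L'vov–Kaplansky conjecture for $n\ge3$, or Mesyan's exact bound $m-1$. We do not compute $C$.

### Method

The outline of the proof of Theorem A follows Vitas [V2]: realize diagonal matrices in special sizes, then glue them. Weyl matrices were used in this problem in [DK, V2].

The main new step is Proposition 3.1. We place independently rescaled copies of a tuple of $k\times k$ Weyl matrices around a cycle, and twist one edge of the cycle by a parameter $\psi\in\mathbb F_k^2$. The resulting linear map splits into $k$ frequencies. Each nonzero frequency can be singular only when $\psi$ lies on one affine line, and $k-1$ lines cannot cover the plane. This works with $k=O(m)$ in every characteristic, and needs no bounds on vanishing sums of roots of unity.

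Theorem B is proved independently in Section 6.

## 2. Notation and gluing

In Sections 2–5, fix $K,D,f$ as in Theorem A. The case $m=1$ is trivial, so let $m\ge2$.

A multilinear polynomial is a sum of commutators exactly when, for each word, the coefficients of its cyclic rotations add up to zero. This is unaffected by field extension, so we may assume that $K$ is the center of $D$. We call the two situations in Theorem A **Case I** and **Case II**. Put $D_0=K$ in Case I and $D_0=D$ in Case II. In both cases $\dim_KD_0<\infty$.

Choose a word occurring in $f$. In Case I, choose it in a rotation class whose coefficients have nonzero sum. Rename the variables so that this word is
$$u\,y_1\cdots y_r\,v,\qquad r=m-2 .$$
Let $\lambda(w)$ be the coefficient of a word $w$ in $f=f(u,v,y)$, and put
$$f_1=\sum_w\lambda(uw)\,w,\qquad g=\sum_w\lambda(uwv)\,w,\qquad h=\sum_{w,w'}\lambda(w\,vu\,w')\,w'w .$$
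Then $g\neq0$. In Case I also $g+h\ne0$, because the coefficient of $y_1\cdots y_r$ in $g+h$ is the chosen rotation sum.

Call a matrix in $M_N(D)$ a **regular value** if it is similar to some $f(u,v,y)$ with $u\in M_N(D)$, with $v,y_i\in M_N(D_0)$, and with $f_1(v,y)$ invertible. The next lemma adapts [V2, Proposition 2.1].

**Lemma 2.1.** *A block matrix whose diagonal blocks are regular values is a regular value.*

*Proof.* After a block diagonal similarity, the $i$th diagonal block, of size $n_i$, equals $f(u^{(i)},v^{(i)},y^{(i)})$ as in the definition. For $z_i\in K$ put $v=\bigoplus z_iv^{(i)}$ and $y=\bigoplus z_iy^{(i)}$. The $(i,j)$ block of $f(u,v,y)$ is obtained by applying to the block $u_{ij}$ an element
$$\Phi_{ij}(z_i,z_j)\in M_{n_i}(D_0)\otimes_KM_{n_j}(D_0)^{\rm op}$$
that depends polynomially on $z_i,z_j$.

For $i\ne j$, the element $\Phi_{ij}(0,1)=1\otimes f_1(v^{(j)},y^{(j)})$ is invertible. These algebras are finite-dimensional and $K$ is infinite, so we can choose nonzero $z_i$ making all $\Phi_{ij}$ with $i\ne j$ invertible. Solve for the off-diagonal blocks of $u$, and put $u_{ii}=z_i^{1-m}u^{(i)}$. The matrix $f_1(v,y)$ is block diagonal with invertible blocks. ∎

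## 3. Diagonal matrices

For a multilinear polynomial $\varphi$ in $y_1,\dots,y_r$, define $\hat\varphi\in K[z_1,\dots,z_r]$ by replacing each word $y_{i_1}\cdots y_{i_r}$ with $z_{i_1}^{r-1}z_{i_2}^{r-2}\cdots z_{i_r}^0$. The map $\varphi\mapsto\hat\varphi$ is linear and injective. Put
$$\Sigma=\begin{cases}\{s\in\{3,4,5\}:\hat g^{\,s}\ne(-\hat h)^s\}&\text{in Case I},\\ \{2,3,4,\dots\}&\text{in Case II}.\end{cases}$$
In Case I we have $|\Sigma|\ge2$, since equality for two coprime exponents would give $g+h=0$.

Call $N$ **admissible** if $N=sk$, where $s\in\Sigma$ and $k$ is a prime with $k>6m$ and $k\ne\operatorname{char}K$.

Fix such an $N$. View $N\times N$ matrices as arrays of $k\times k$ blocks indexed by $j\in\mathbb Z/s$. Let $S$ be the $k\times k$ cyclic shift, which sends each standard basis vector to the next. A block has *degree* $e\in\mathbb F_k$ if it is a diagonal matrix times $S^e$.

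Given $e\in\mathbb F_k$, put $e_0=e$ and $e_j=0$ for $j\neq0$, and define two $K$-spaces.

* $\mathcal X_e$ consists of the tuples $(v,y)$ in which each $y_i$ is block diagonal with blocks of degree $1$, and $v$ has only the blocks $(j+1,j)$, of degree $e_j$.
* $\mathcal U_e$ consists of the matrices $u$ having only the blocks $(j,j+1)$, of degree $-r-e_j$. It has dimension $N$.

In every word of $f$, the block $(j,j+1)$ of $u$ meets only the block $(j+1,j)$ of $v$, and the degrees add up to zero. So for $(v,y)\in\mathcal X_e$, the linear map
$$\Lambda(u)=f(u,v,y)$$
sends $\mathcal U_e$ into the diagonal matrices. Write $\Lambda=\Lambda'+\Lambda''$, where $\Lambda''$ collects the terms that use the block $(0,1)$ of $u$ in a word where $v$ precedes $u$.

**Proposition 3.1.** *There are $e\in\mathbb F_k$ and $(v,y)\in\mathcal X_e$ such that $f_1(v,y)$ and $\Lambda'$ are invertible, and $\Lambda$ has rank $N$ in Case I and rank $N-1$ in Case II.*

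*Proof.* In Case II all values have trace zero, so the rank is at most $N-1$. For fixed $e$, the required conditions are therefore Zariski open in $\mathcal X_e$. Since $K$ is infinite, it suffices to satisfy them over $\overline K$.

**Step 1: Weyl matrices.** Let $\omega\in\overline K$ be a primitive $k$th root of unity and $Z=\operatorname{diag}(1,\omega,\dots,\omega^{k-1})$, so that $ZS=\omega SZ$. For $\xi\in\mathbb F_k^2$ put $W_\xi=S^{\xi_1}Z^{\xi_2}$. Then $W_\xi W_\eta$ is a nonzero multiple of $W_{\xi+\eta}$, and
$$W_\eta^{-1}W_\xi W_\eta=\langle\xi,\eta\rangle W_\xi,\qquad \langle\xi,\eta\rangle=\omega^{\xi_2\eta_1-\xi_1\eta_2}.\tag{1}$$

Consider the polynomial $\hat g\cdot(\hat g^{\,s}-(-\hat h)^s)$ in Case I, and $\hat g$ in Case II. It is nonzero and has degree less than $k$ in each variable. So it is nonzero at some point $(\omega^{b_1},\dots,\omega^{b_r})$. Put
$$Y_i=SZ^{b_i},\qquad \Pi=Y_1\cdots Y_r,\qquad a_T=\sum_{i\in T}(1,b_i)\in\mathbb F_k^2,$$
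where $T\subseteq[r]=\{1,\dots,r\}$. For every multilinear $\varphi$,
$$\varphi(Y)=\hat\varphi(\omega^{b_1},\dots,\omega^{b_r})\,S^rZ^{b_1+\dots+b_r}.$$

For $c\in\mathbb F_k$ and $T\subseteq[r]$, define scalars $\alpha_{c,T}$ and $\beta_{c,T}$ by
$$\alpha_{c,T}Z^c=\sum\lambda(w_1uw_2vw_3)\;w_1(Y)\,Z^c\Pi^{-1}\,w_2(Y)\,w_3(Y),$$
$$\beta_{c,T}Z^c=\sum\lambda(w_1vw_2uw_3)\;w_1(Y)\,w_2(Y)\,Z^c\Pi^{-1}\,w_3(Y).$$
The first sum runs over the words for which $T$ is the set of indices in $w_2$. The second runs over those for which $T$ is the set of indices in $w_1w_3$. Every summand is a multiple of $Z^c$. We need three facts.

**(a)** We have $\alpha_{c,[r]}I=\Pi^{-1}g(Y)\ne0$ for every $c$.

**(b)** We have $\beta_{0,[r]}I=\Pi^{-1}h(Y)$, because a scalar product of invertible matrices is unchanged by cyclic rotation. Hence $(-\beta_{0,[r]}/\alpha_{0,[r]})^s\ne1$ in Case I.

**(c)** For fixed $T$, the scalar $\beta_{c,T}$ is a polynomial of degree at most $r$ in $\omega^{-c}$. Indeed, moving $Z^c$ to the left past $w_1(Y)w_2(Y)$ produces the factor $\omega^{-c|w_1w_2|}$.

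**Step 2: the substitution.** Let $\psi\in\mathbb F_k^2$, and let $e$ be its first coordinate. Put $\psi^{(0)}=\psi$ and $\psi^{(j)}=0$ for $j\ne0$. Take the block $(j+1,j)$ of $v$ to be $V_j=W_{\psi^{(j)}}$. Take the $j$th diagonal block of $y_i$ to be $d_{ij}Y_i$, with $d_{ij}\ne0$.

Put $t_{ij}=d_{i,j+1}/d_{ij}$, and write $t_j=(t_{1j},\dots,t_{rj})$ and $t_j^T=\prod_{i\in T}t_{ij}$. We treat $t_0,\dots,t_{s-2}$ as independent tuples of variables. Then $t_{s-1}=(t_0\cdots t_{s-2})^{-1}$ coordinatewise.

Let $u_{j,c}$ have the single nonzero block $Z^c\Pi^{-1}V_j^{-1}/\prod_id_{ij}$, in position $(j,j+1)$. These matrices form a basis of $\mathcal U_e\otimes\overline K$.

Words with $u$ before $v$ send $u_{j,c}$ to diagonal block $j$. The other words send it to diagonal block $j+1$. In both cases the set $T$ defined above records the $y_i$ that are evaluated in block $j+1$. By (1), $\Lambda(u_{j,c})$ equals $P_{c,j}Z^c$ in block $j$ and $Q_{c,j}Z^c$ in block $j+1$, where
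$$P_{c,j}=\sum_T\alpha_{c,T}\,\langle a_T,\psi^{(j)}\rangle\,t_j^T,\qquad Q_{c,j}=\sum_T\beta_{c,T}\,\langle a_T-(0,c),\psi^{(j)}\rangle\,t_j^T .$$
For the second formula, note that $V_j$ and $V_j^{-1}$ enclose $w_2(Y)Z^c\Pi^{-1}$, which is a multiple of $W_{(0,c)-a_T}$.

Thus $\Lambda$ is a direct sum of $k$ cyclic bidiagonal $s\times s$ matrices $\Lambda_c$, with determinants
$$\Delta_c=\prod_jP_{c,j}-\prod_j(-Q_{c,j}).$$
By (a), every $P_{c,j}$ is a nonzero Laurent polynomial. For every $\psi$ and generic $t$, we get the following.

* Each $\Lambda_c$ has rank at least $s-1$.
* The map $\Lambda'$ is invertible, since its $c$th summand has determinant $\prod_jP_{c,j}$.
* The matrix $f_1(v,y)$ is invertible. It has only the blocks $(j+1,j)$. Each equals $(\prod_id_{ij})\Pi V_j$ times a polynomial in $t_j$ whose coefficient of $t_j^{[r]}$ is $\alpha_{0,[r]}\neq0$.

It remains to choose $\psi$ so that the Laurent polynomial $\Delta_c$ is nonzero for all $c\ne0$, and in Case I also for $c=0$.

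**Step 3: comparing leading coefficients.** If all $\beta_{c,T}$ vanish for a given $c$, then $\Delta_c\ne0$ for every $\psi$.

Otherwise, order the Laurent monomials lexicographically, and let $t_0^{T_c}$ be the leading monomial of $Q_{c,0}$. The set $T_c$ does not depend on $\psi$. The leading monomial of $P_{c,0}$ is $t_0^{[r]}$, and the factors with $j\ne0$ do not involve $\psi$. If $\Delta_c=0$, the two products have equal leading coefficients, so
$$\langle\nu_c,\psi\rangle=\kappa_c,\qquad\text{where }\ \nu_c=a_{[r]\setminus T_c}+(0,c),\tag{2}$$
and $\kappa_c$ does not depend on $\psi$.

The first coordinate of $\nu_c$ is $r-|T_c|$, and $r<k$. Hence $\nu_c\neq0$ unless $c=0$ and $T_0=[r]$. When $\nu_c\ne0$, the solutions of (2) lie on one affine line in $\mathbb F_k^2$ with direction $\nu_c$.

The $k-1$ lines belonging to $c\ne0$ cannot cover $\mathbb F_k^2$. This proves Case II.

**Step 4: the zero frequency in Case I.** Suppose first that $\beta_{0,[r]}\ne0$. We claim that $\Delta_0\neq0$ for every $\psi$, so that Step 3 finishes the proof. Put
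$$R(t)=-\frac{\sum_T\beta_{0,T}t^T}{\sum_T\alpha_{0,T}t^T},\qquad \zeta=\big(\langle a_{\{i\}},\psi\rangle\big)_{i\in[r]} .$$
If $\Delta_0=0$, then
$$R(\zeta t_0)R(t_1)\cdots R(t_{s-1})=1.\tag{3}$$
Since $s\ge3$, replacing $(t_0,t_1)$ by $(zt_0,z^{-1}t_1)$ changes only the first two factors. Hence $R(zt)/R(t)$ does not depend on $t$. The numerator and denominator of $R$ have the same leading monomial, so this ratio is $1$. Thus $R$ is the constant $-\beta_{0,[r]}/\alpha_{0,[r]}$, and (3) contradicts (b).

Now suppose that $\beta_{0,[r]}=0$. Then each of the $k$ frequencies excludes at most one line. We may assume that every $T_c$ is defined, since otherwise there are at most $k-1$ lines. Let $T^*$ be the largest of the $T_c$ in the monomial order. By (c), $T_c=T^*$ for at least $k-r\ge2$ values of $c$.

If $T^*\ne[r]$, two such vectors $\nu_c$ have the same nonzero first coordinate and different second coordinates. If $T^*=[r]$, such a vector is $(0,c)\ne0$, while $\nu_0$ has nonzero first coordinate. In either case two of the $k$ lines are not parallel. They meet, so the union of the lines has fewer than $k^2$ points. Choose $\psi$ outside it. ∎

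We now pass from $K$ to $D$. Write $\operatorname{Trd}$ for the reduced trace.

**Proposition 3.2.** *Let $N$ be admissible.*

*In Case I, every diagonal matrix in $M_N(D)$ is a regular value.*

*In Case II, there are $K$-subspaces $H,H'\subseteq D$ with*
$$H+H'=\ker\operatorname{Trd}_D,\qquad H\cap K=H'\cap K=0,$$
*such that every diagonal matrix in $M_N(D)$ whose entries have sum in $H\cup H'$ is a regular value.*

*Proof.* Take $(v,y)$ from Proposition 3.1. In Case I, the map $\Lambda\otimes1_D$ is onto the diagonal matrices.

In Case II, $\Lambda$ maps onto the diagonal matrices over $K$ with sum zero. The polynomial $\delta(z)=\det(\Lambda'+z\Lambda'')$ is nonzero, since $\delta(0)\ne0$. Choose $\gamma\in D^\times$ whose eigenvalues in the matrix algebra $D\otimes\overline K$ are distinct, with no ratio of two different eigenvalues a root of $\delta$. These are nonempty Zariski open conditions, and $D$ is dense in $D\otimes\overline K$.

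The map $\theta(x)=\gamma x\gamma^{-1}$ is diagonalizable over $\overline K$. Therefore
$$D=C_D(\gamma)\oplus H,\qquad H=(\theta-1)D=[\gamma,D],$$
where $C_D(\gamma)$ is the centralizer. In particular $H\cap K=0$.

Multiply the block $(1,0)$ of $v$ by $\gamma$. This keeps $f_1(v,y)$ invertible. If $U$ is the block $(0,1)$ of $u$, then words with $u$ before $v$ now involve $U\gamma$, and the others involve $\gamma U=\theta(U\gamma)$. Taking $U\gamma$ as the new variable, the map $u\mapsto f(u,v,y)$ on $\mathcal U_e\otimes D$ becomes
$$\Lambda'\otimes1+\Lambda''\otimes\theta .$$
On $\mathcal U_e\otimes C_D(\gamma)$ this is $\Lambda\otimes1$. By the choice of $\gamma$, it maps $\mathcal U_e\otimes H$ bijectively onto the diagonal matrices with entries in $H$. So its image consists of all diagonal matrices with sum in $H$.

Finally, choose two such elements $\gamma,\gamma'$ with common centralizer $K$. This is again a nonempty open condition. Under the reduced trace form, $[\gamma,D]^\perp=C_D(\gamma)$. Hence $H'=[\gamma',D]$ satisfies $H+H'=K^\perp=\ker\operatorname{Trd}_D$. ∎

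## 4. From diagonal matrices to all matrices

Call a matrix **eligible** if it is noncentral and, in Case II, has reduced trace zero. Call $n$ **good** if every eligible matrix in $M_n(D)$ is a regular value.

### A normal form

A finitely generated torsion module over the principal ideal domain $D[t]$ is a direct sum of cyclic modules [Jac, Chapter 3]. So every matrix $M$ over $D$ is similar to a direct sum of companion matrices. Choose such a decomposition with the fewest summands of size $1$.

A noncentral diagonal $2\times2$ matrix has a cyclic vector. So if there are at least two summands of size $1$, they all equal the same element of $K$. In particular, a noncentral $M$ has a summand of size at least $2$.

In a summand of size $l$ with cyclic vector $e_1$, choose any $\mu_1,\dots,\mu_{l-1}\in D$ and use the basis defined by $e_{j+1}=Me_j-e_j\mu_j$. In this basis:

* the diagonal is $\mu_1,\dots,\mu_{l-1},\mu_l$ for some $\mu_l\in D$;
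* the entries $(j+1,j)$ equal $1$;
* all other nonzero entries lie in the last column.

The monic annihilator of $e_1$ agrees with $(t-\mu_1)\cdots(t-\mu_l)$ in degrees $l$ and $l-1$. So $\mu_1+\dots+\mu_l$ does not depend on the choices, and every diagonal with this sum can be obtained.

**Lemma 4.1.** *Let $N=sk$ be admissible, with $s=7$ in Case II. Then $2N$ is good.*

*Proof.* Put an eligible matrix $M$ of size $2N$ in normal form. Color the indices of each summand alternately with two colors. The number of summands of odd size is even, so we can give each color $N$ indices. By Lemma 2.1, it suffices to make both principal submatrices of a single color regular values.

In a summand of size $l$, the only off-diagonal entries joining indices of the same color are the entries $(j,l)$ with
$$j\in J=\{l-2,l-4,\dots\}\cap\mathbb Z_{>0}.$$
Suppose that
$$\mu_j\in K\quad\text{and}\quad\mu_j\ne\mu_l\qquad(j\in J).\tag{4}$$
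Then a unitriangular similarity of the principal submatrix removes these entries and leaves its diagonal unchanged.

In each summand with $l\ge2$, we can satisfy (4) by taking $\mu_1=\dots=\mu_{l-2}=0$ and $\mu_l=1$. By Proposition 3.2, this proves Case I.

In Case II, the sum of all diagonal entries has reduced trace zero. Write it as $\tau+\tau'$ with $\tau\in H$ and $\tau'\in H'$. Single out one summand with $l\ge2$, and keep the above choice in the others.

In this summand let $\mu_1,\dots,\mu_{l-2}$ range over $K$. Choose $\mu_l$ so that the diagonal entries of its color add up to $\tau$. This determines $\mu_{l-1}$, and the entries of the other color add up to $\tau'$. We have
$$\mu_l=\rho-\sum_{j\in J}\mu_j$$
for a fixed $\rho\in D$. For $j\in J$, the difference $\mu_l-\mu_j$ is a nonconstant affine function of the free parameters, unless $\operatorname{char}K=2$ and $|J|=1$. Since $K$ is infinite, we can satisfy (4) outside this exception, and Proposition 3.2 applies.

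In the exceptional case $l\in\{3,4\}$, and (4) says that $\rho\ne0$. If another summand has size at least $2$, we can arrange this by changing its last diagonal entry to another nonzero element.

Otherwise, the remaining summands all equal some $\mu\in K$. Since $N$ is odd,
$$\rho=\tau-(N-2)\mu=\tau+\mu .$$
We may also interchange $\tau$ and $\tau'$. As $H\cap K=H'\cap K=0$, we are done unless $\mu=\tau=\tau'=0$.

In that last case take all $\mu_j=0$. Then $M$ has zero diagonal and is supported on at most four indices. Divide the $14k$ indices into sets of sizes $3k,3k,4k,4k$, each containing at most one of these indices. The four diagonal blocks are zero and have admissible sizes, so they are regular values. Apply Lemma 2.1. ∎

**Lemma 4.2.** *If $n$ is good and $N\le n/2$ is admissible, then $n+N$ is good.*

*Proof.* Put an eligible matrix of size $n+N$ in normal form. Consider the indices of the summands of size $1$, together with the indices $l-1,l-3,\dots$ in each summand of size $l\ge2$. There are at least $(n+N)/3\ge N$ of them, and their principal submatrix is diagonal.

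Select $N$ of them, including the index $l-1$ of some summand with $l\ge2$. Adjust that $\mu_{l-1}$ so that the selected diagonal entries have sum zero. After reordering, the matrix is
$$\begin{pmatrix}B&F\\ G&E\end{pmatrix}.$$
Here $B$ is a regular value by Proposition 3.2, and $G\neq0$ because it contains the entry $(l,l-1)$.

Suppose $E$ is central. Since $n>N$, there is a nonzero row $\phi$ with $\phi G=0$. Choose a column $x$ with $Gx\ne0$, and put $X=x\phi$. Conjugation by $\left(\begin{smallmatrix}1&X\\0&1\end{smallmatrix}\right)$ leaves $B$ unchanged and replaces $E$ by $E-GX$. This is noncentral, because $GX$ is nonzero and nilpotent.

So we may assume that $E$ is noncentral. In Case II it also has reduced trace zero. Thus $E$ is a regular value, and Lemma 2.1 applies. ∎

## 5. Proof of Theorem A

We use Vinogradov's theorem with almost equal summands, first proved by Haselgrove [Ha]; see [MMS] for a stronger form. It states that *for every $\varepsilon>0$, every sufficiently large odd integer $L$ is a sum of three primes, each within $\varepsilon L$ of $L/3$.*

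**Lemma 5.1.** *There is an absolute constant $C_0$ such that every integer $L\ge C_0m$ is a sum of primes that exceed $6m$ and differ from $\operatorname{char}K$.*

*Proof.* Every large $L$ is a sum of three or four primes in $[L/5,\,2L/5]$. For odd $L$ this is the quoted theorem. For even $L$, first subtract a prime close to $L/4$, which exists by the prime number theorem.

By first splitting $L$ into three nearly equal parts, we can also write it as a sum of primes in $[L/16,\,L/7]$. The two intervals are disjoint, so one of them does not contain $\operatorname{char}K$. For large $C_0$, all these primes exceed $6m$. ∎

In Case I choose distinct $s,s'\in\Sigma$. In Case II take $(s,s')=(7,3)$. In both cases $s$ and $s'$ are coprime and at most $7$. Let $n\ge Cm$, where $C$ is a sufficiently large absolute constant.

By the prime number theorem, there is a prime $k\ne\operatorname{char}K$ with $n/3\le sk\le 2n/5$. Then $k>6m$, so $N=sk$ is admissible. By Lemma 4.1, $2N$ is good.

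The remainder $n-2N$ lies in $[n/5,\,n/3]$. Since $s,s'$ are coprime, we can write
$$n-2N=sL+s'L',\qquad L,L'\ge n/100 .$$
By Lemma 5.1, $n-2N$ is a sum of admissible numbers. Each is at most $n/3\le N$. Adding them to $2N$ one at a time, Lemma 4.2 shows that $n$ is good.

It remains to treat central matrices. In Case I they are diagonal, and $n$ is a sum of admissible numbers, so Proposition 3.2 and Lemma 2.1 apply.

In Case II, suppose that $p=\operatorname{char}K$ divides $n$ and $n\ge Cpm$. Applying Lemma 5.1 to $n/p$ writes $n$ as a sum of admissible numbers $pk$. A scalar block of size $pk$ has diagonal sum zero, so the same two results apply. ∎

## 6. Proof of Theorem B

Now $K$ is any field. Changing one argument at a time is a method of [KMR, Ma], and evaluation on a quaternion basis appears in [Ma2]. We combine these with minimal choices and with the freedom to change the quaternion basis.

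Say that a tuple $z$ is *between* tuples $x$ and $x'$ if $z\ne x,x'$ and $z_i\in\{x_i,x_i'\}$ for all $i$.

**Lemma 6.1.** *Let $F$ be a multilinear map.*

1. *If $x\neq x'$ and $F$ vanishes on all tuples between them, then the image of $F$ contains $KF(x)+KF(x')$.*
2. *If the target of $F$ has dimension two, then the image of $F$ is a subspace.*

*Proof.* For (1), substitute $\alpha x_i+\beta x_i'$ at one place where the tuples differ, and $x_i+x_i'$ at the other such places. The value is $\alpha F(x)+\beta F(x')$.

For (2), we may assume that $F$ has two independent values. Choose $x,x'$ with independent values that differ in as few places as possible. The value at any tuple between them lies in $KF(x)\cap KF(x')=0$. Apply (1). ∎

### Trace zero values

We include the short proof of Malev's result [Ma]. If all values of $f$ are scalar, the image is $0$ or $K$. Otherwise some value has a nonzero off-diagonal entry. Hence some tuple of matrix units gives a nonzero multiple of $e_{12}$ or $e_{21}$.

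Let each variable range over the diagonal or the antidiagonal matrices, according to this tuple. By Lemma 6.1, the values form a subspace of the antidiagonal matrices. It is stable under conjugation by $e_{12}+e_{21}$, so it contains them all. Every nonscalar matrix of trace zero is similar to an antidiagonal one, and is therefore a value.

In particular, some value has a nonzero diagonal part. The same argument then gives a nonzero subspace of diagonal values that is stable under exchanging the two entries. In characteristic $2$, such a subspace contains $I$.

So the image contains $\mathfrak{sl}_2(K)$ in every characteristic. Assume from now on that some value has nonzero trace. We must show that every matrix of nonzero trace is a value.

### Characteristic two

Let $\operatorname{tr}w\ne0$, and put $E=K[w]$ and $\bar w=w+\operatorname{tr}w$. The matrices $w,\bar w$ are nonscalar and have the same characteristic polynomial, so $jwj^{-1}=\bar w$ for some invertible $j$. Then $M_2(K)=E\oplus Ej$ is a $\mathbb Z/2$-grading. The elements of $Ej$ have trace zero, since $[w,z]=(\operatorname{tr}w)z$ for $z\in Ej$.

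By multilinearity, some homogeneous tuple has a value $a\in E$ with $\operatorname{tr}a\ne0$. Let each variable range over the corresponding homogeneous component. By Lemma 6.1, the values form a subspace of $E$, and it is stable under conjugation by $j$. It contains the nonscalar matrix $a$ and the nonzero scalar $a+jaj^{-1}=\operatorname{tr}a$. So it equals $E$ and contains $w$.

### Characteristic different from two

For $a,b\in K^\times$, consider the quaternion algebra with basis $q_0=1$, $q_1$, $q_2$, $q_3=q_1q_2=-q_2q_1$, where $q_1^2=a$ and $q_2^2=b$.

For $\chi\in\{0,1,2,3\}^m$, the value $f(q_{\chi_1},\dots,q_{\chi_m})$ is a multiple of a single $q_c$. If it is nonzero, say that $\chi$ has **color** $c$. Otherwise $\chi$ is uncolored.

Over $\overline K$, any two such algebras are isomorphic by a map taking $q_1,q_2,q_3$ to nonzero multiples of $q_1,q_2,q_3$ in any prescribed order. So the coloring is independent of $(a,b)$ and is equivariant under permutations of $1,2,3$. All four colors occur, because the values of $f$ span $M_2(K)$.

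Among the pairs consisting of a tuple of color $0$ and a tuple of nonzero color, choose one differing in the fewest places. By symmetry, we may assume that the second color is $1$. Every tuple between the two is uncolored. By Lemma 6.1, the image contains $K+Kq_1$ for every quaternion basis of $M_2(K)$. Every invertible matrix of trace zero occurs as $q_1$ in such a basis.

Only the matrices $\alpha I+\nu$, with $\alpha\ne0$ and $\nu\ne0$ nilpotent, remain. They are all scalar multiples of conjugates of one another, so it suffices to obtain one of them.

Choose a box $\prod_iB_i\subseteq\{0,1,2,3\}^m$ that is minimal among those containing color $0$ and at least two other colors. Substituting $x_i=\sum_{c\in B_i}t_{ic}q_c$ gives
$$f=F_0q_0+F_1q_1+F_2q_2+F_3q_3 .$$
Each $F_c$ is linear in each group of variables $(t_{ic})_{c\in B_i}$, and different $F_c$ have no monomial in common. Which monomials occur does not depend on $(a,b)$.

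**First case: one of $F_1,F_2,F_3$ is zero.** By symmetry let $F_3=0$. Take $(a,b)=(1,-1)$. Then the algebra is $M_2(K)$, and $q_1\pm q_2$ are nilpotent.

The ratio $F_1/F_2$ is nonconstant, so it depends on some group $i$. Regard $F_0,F_1,F_2$ as linear forms in that group. Multiply a nonzero $2\times2$ minor of the coefficients of $F_1,F_2$ by a nonzero coefficient of $F_0$. The product is nonzero and homogeneous of degree $3$ in each other group.

A nonzero cubic form cannot vanish identically over a field with at least three elements. So we can specialize the other groups, one at a time, so that $F_1,F_2$ become independent linear forms and $F_0$ stays nonzero.

The vectors satisfying $F_1=\pm F_2\neq0$ span the space of group $i$. Hence $F_0\ne0$ at one of them. This gives the required value.

**Second case: all $F_c$ are nonzero.** Take $(a,b)=(2,2)$. Then $q_3^2=-4$, so all the elements $\pm q_1\pm q_2\pm q_3$ are nilpotent. In particular the algebra is again $M_2(K)$.

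Suppose $|B_i|\ge2$. By minimality, each variable of group $i$ divides $F_0$ or divides at least two of $F_1,F_2,F_3$. Two variables of the same group cannot divide the same $F_c$. So $|B_i|=2$, one variable divides $F_0$, and the other divides at least two of $F_1,F_2,F_3$. Call the latter variable $t_i$.

Set all variables other than these $t_i$ equal to $1$. Then $F_0$ is a nonzero constant. For $c=1,2,3$, the function
$$G_c=F_c\Big/\prod_it_i$$
is a nonzero polynomial of degree at most one in each $z_i=t_i^{-1}$. Each $z_i$ occurs in at most one $G_c$. The $G_c$ are pairwise nonproportional, so at least two of them are nonconstant.

Give the variables of the third one nonzero values so that it takes a value $\gamma\ne0$. This is possible because $|K^\times|\ge2$.

A nonconstant polynomial of degree at most one in each variable takes, at nonzero arguments, every value in $K$ with at most one exception. To see this, specialize all variables but one so that the coefficient of that variable stays nonzero. Since $\gamma\ne-\gamma$, we can make each of the other two $G_c$ equal to $\gamma$ or $-\gamma$. The resulting value of $f$ is
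$$F_0+\gamma\Big(\prod_it_i\Big)(\pm q_1\pm q_2\pm q_3),$$
which is a nonzero scalar plus a nonzero nilpotent. ∎
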